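\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\df}{\,\mathrm{d}}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\area}{\mathop{\rm area}\nolimits}
\renewcommand{\div}{\mathop{\rm div}\nolimits}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Entire minimal graphs in Heisenberg space at infinity]{A sharp half-space theorem and the asymptotic behavior of entire minimal graphs in Heisenberg space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the entire minimal graphs of the Heisenberg space $\Nil(\tau)$ at infinity. We first prove that a properly immersed minimal surface which rises sublinearly above an arbitrary entire minimal graph is a vertical translate of that graph. This rate is optimal for every entire minimal graph, and it gives the linear Collin--Krust estimate conjectured by Manzano and Nelli whenever one of the two graphs is entire. We then show that each entire minimal graph is asymptotic to a unique explicit cone, find all the cones that occur, and compute the leading term of the area. Finally, we classify the entire minimal graphs of linear growth: through their radial slopes at infinity, they correspond, up to vertical translations, to the bounded measurable functions on the circle with zero mean.
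\end{abstract}

\maketitle

\section{Introduction}

The Heisenberg space $\Nil(\tau)$, $\tau>0$, is the homogeneous $3$-manifold that fibers over $\R^2$ with bundle curvature $\tau$. Its entire minimal graphs, which play the role of the non-vertical planes of $\R^3$, form an infinite-dimensional family. Fern\'andez and Mira~\cite{FM} parametrized this family by holomorphic quadratic differentials. Since their parametrization does not reveal the shape of the surfaces, they asked for a description of the global behavior of these graphs, and for geometric characterizations of the invariant ones.

The results obtained so far concern mostly orders of growth. Let $r$ be the distance to the origin in $\R^2$. Manzano and Nelli~\cite{MN} proved that the height of a non-constant entire minimal graph grows at least as $r$ and at most as $r^3$. Manzano~\cite{Man} has recently lowered the upper bound to $r^2$, as conjectured in~\cite{MN}, and deduced that the area inside vertical cylinders grows cubically. Here we study three finer questions: how close a minimal surface can stay to an entire graph, what the graph looks like at the scale $r^2$, and which graphs grow as slowly as $r$.

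The first question is related to the half-space theorem of Daniel, Meeks and Rosenberg~\cite{DMR}, which says that a properly immersed minimal surface on one side of an entire minimal graph $z=u(x)$ is a vertical translate of it. We prove that the conclusion persists if the surface is only assumed to lie in a region
\[z\leq u(x)+o(r),\]
with no hypothesis on its area, curvature or topology (Theorem~\ref{thm:separation} and Corollary~\ref{coro:half-space}). There is no $u$ for which $o(r)$ can be replaced by $O(r)$. The surface is also allowed to have boundary. As a consequence, a minimal graph that agrees with $u$ on the boundary of a domain either coincides with $u$ or separates from it at least linearly (Corollary~\ref{coro:collin-krust}). This was proved for $u=0$ in~\cite[Theorem 7]{MN}, and conjectured there for any two graphs. For comparison, the classical estimate of Collin and Krust~\cite{CK}, extended to Killing submersions in~\cite{LR,DP}, is logarithmic.

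The argument in~\cite{MN} uses that the area element of the graph $u=0$ is of order $r$ in every direction. This fails in general, and for the saddle $u=\tau x_1x_2$ that argument only yields $r/\log r$. Our main new tool is an exhaustion of the plane adapted to the graph, which replaces the round disks (Lemma~\ref{lemma:exhaustion}). We build it from a surface parallel to the spacelike constant mean curvature graph in Lorentz--Minkowski space $\LL^3$ associated with $u$ by Lee's extension~\cite{Lee} of the Calabi duality.

As for the second question, we associate with each closed set $E\subset\Sph^1$ with at least two points an explicit function $U_E$, homogeneous of degree two. We prove that every entire minimal graph satisfies
\[u=U_E+o(r^2)\]
for exactly one $E$, and that all such sets occur (Theorem~\ref{thm:cone}). The graphs of the functions $U_E$ are among the sub-Riemannian minimal cones constructed by Ritor\'e~\cite{Rit} and by Nicolussi Golo and Ritor\'e~\cite{NR}. It follows that the area inside the cylinder of radius $R$, divided by $R^3$, has a limit, which we compute in terms of $E$. We also characterize the invariant graphs of Figueroa, Mercuri and Pedrosa~\cite{FMP} by their cones (Corollary~\ref{coro:bernstein}).

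The third question has a complete answer, in the form of a Fatou-type theorem. If $u$ grows at most linearly, then
\[\psi(\theta)=\lim_{r\to\infty}\frac{u(re^{i\theta})}{r}\]
exists almost everywhere and determines $u$ up to a constant. The functions $\psi$ so obtained are exactly the elements of $L^\infty(\Sph^1)$ with zero mean (Theorem~\ref{thm:linear}). Non-planar examples of this kind had been constructed by Cartier~\cite{Car} as deformations of the graph $u=0$. Together with the half-space theorem, this shows that the sign of $\int\psi$ decides whether there are properly immersed minimal surfaces below a Euclidean cone $z=r\psi(\theta)$ (Corollary~\ref{coro:cones}). The existence assertions in Theorems~\ref{thm:cone} and~\ref{thm:linear} rest on Lorentzian results of Treibergs~\cite{Tre}, Choi and Treibergs~\cite{CT}, and Bonsante, Seppi and Smillie~\cite{BSS}.

We do not settle the Collin--Krust conjecture of~\cite{MN} when neither graph is entire, nor do we discuss its variant for domains of bounded width.

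Section~\ref{sec:equation} recalls the duality and constructs the exhaustion. Sections~\ref{sec:half-space}, \ref{sec:cones} and~\ref{sec:linear} treat the three questions in turn, and Table~\ref{table} collects the resulting picture.

\begin{table}[ht]
\centering
\begin{tabular}{|c||c|c|}
\hline
Height & Entire minimal graphs & $\lim R^{-3}\area(\Sigma\cap C_R)$\\
\hline\hline
$o(r)$ & constants~\cite{MN} & $\frac{2\pi\tau}{3}$\\
\hline
$O(r)$ & one for each $\psi\in L^\infty(\Sph^1)$ with $\int\psi=0$ & $\frac{2\pi\tau}{3}$\\
\hline
$o(r^2)$ & those with $E=\Sph^1$ & $\frac{2\pi\tau}{3}$\\
\hline
not $o(r^2)$ & $u=U_E+o(r^2)$ with $E\neq\Sph^1$ & $>\frac{2\pi\tau}{3}$, see~\eqref{eqn:area}\\
\hline
\end{tabular}
\medskip
\caption{Entire minimal graphs in $\Nil(\tau)$, up to vertical translations.}
\label{table}
\end{table}

\section{Minimal graph equation in $\Nil(\tau)$ and duality}\label{sec:equation}

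Let $J$ be the rotation of angle $\frac\pi2$ in $\R^2$, and write $x\times y=\langle Jx,y\rangle=x_1y_2-x_2y_1$. We model $\Nil(\tau)$ as $\R^2\times\R$, with coordinates $(x,z)$ and metric $|\!\df x|^2+(\df z-\tau\,x\times\df x)^2$. Vectors will be expressed in the orthonormal frame $\{\partial_{x_1}-\tau x_2\partial_z,\ \partial_{x_2}+\tau x_1\partial_z,\ \partial_z\}$. The rotations about the $z$-axis, the map $(x_1,x_2,z)\mapsto(x_1,-x_2,-z)$, and the left translations
\[L_{a,c}(x,z)=(x+a,\ z+\tau\,a\times x+c)\]
are isometries. We put $r=|x|$, $D_R=\{r<R\}\subset\R^2$ and $C_R=D_R\times\R$. Unless otherwise indicated, differential operators and integrals are those of the Euclidean plane.

The graph $\Sigma_u$ of a function $u$ has area element $W_u$ and upward unit normal $N_u$, where
\[Gu=\nabla u-\tau Jx,\qquad W_u=\sqrt{1+|Gu|^2},\qquad Tu=\frac{Gu}{W_u},\qquad N_u=\Bigl(-Tu,\frac1{W_u}\Bigr).\]
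It is minimal if and only if
\begin{equation}\label{eqn:minimal}
\div Tu=\frac{1}{W_u}\operatorname{trace}\bigl((I-Tu\otimes Tu)D^2u\bigr)=0.
\end{equation}
A function $\zeta$ on $\R^2$ can be regarded as a function on $\Sigma=\Sigma_u$. Its intrinsic gradient $\nabla^\Sigma\zeta$ is the tangent part of the vector $(\nabla\zeta,0)$, so that $W_u^{-1}|\nabla\zeta|\leq|\nabla^\Sigma\zeta|\leq|\nabla\zeta|$.

Replacing $u(x)$ by $2\tau\,u(\frac{x}{2\tau})$ turns minimal graphs in $\Nil(\tau)$ into minimal graphs in $\Nil(\frac12)$, by means of a homothety. \emph{Theorems and corollaries will be stated for any $\tau>0$, but everywhere else we assume that $\tau=\frac12$.}

\subsection{The dual graph}
Let $u$ be an entire solution of~\eqref{eqn:minimal}, and write $W=W_u$ and $p=JTu$. Then $p=\nabla v$ for a function $v$, unique up to a constant, and
\begin{equation}\label{eqn:twin}
W=\frac1{\sqrt{1-|p|^2}},\qquad Wp=J\nabla u+\frac x2.
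\end{equation}
Taking the divergence we get
\begin{equation}\label{eqn:cmc}
\div\left(\frac{\nabla v}{\sqrt{1-|\nabla v|^2}}\right)=1.
\end{equation}
This means that $X=(x,v)$ is an entire spacelike graph with mean curvature $\frac12$ in $\LL^3$, whose future unit normal is $\widetilde N=(Wp,W)$. Conversely, each entire solution of~\eqref{eqn:cmc} determines by~\eqref{eqn:twin} an entire minimal graph, up to a constant. This is the duality in~\cite{Lee}. For instance, $u=0$ is dual to the hyperboloid $v_*=\sqrt{4+r^2}$, for which $Wp=\frac x2$.

As $v$ is $1$-Lipschitz, $r-v(r\xi)$ is non-decreasing in $r$ for each $\xi\in\Sph^1$, and
\begin{equation}\label{eqn:support}
\varphi_v(\xi):=\lim_{r\to\infty}\bigl(r-v(r\xi)\bigr)=\sup_{x\in\R^2}\bigl(\langle x,\xi\rangle-v(x)\bigr)\in\R\cup\{+\infty\}.
\end{equation}
This is the null support function of $v$. We will use the following known facts.
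\begin{enumerate}[label=(L\arabic*)]
\item Every entire solution of~\eqref{eqn:cmc} is convex~\cite{CY,Tre}.
\item If $E\subset\Sph^1$ is closed and has at least two points, there is an entire solution $v$ of~\eqref{eqn:cmc} such that $\lim_{\lambda\to\infty}\lambda^{-1}v(\lambda x)=\max_{\xi\in E}\langle x,\xi\rangle$ for all $x$~\cite{Tre,CT}.
\item The map $v\mapsto\varphi_v$ is a bijection from the entire solutions of~\eqref{eqn:cmc} onto the lower semicontinuous functions $\Sph^1\to\R\cup\{+\infty\}$ that are finite at two or more points~\cite{BSS}.
\end{enumerate}

Consider the map $Y:\R^2\to\R^2$ given by
\[Y=x-Wp.\]
It is the projection of $X-\widetilde N$, the classical parallel surface of Bonnet. We write $|\nabla^\Sigma Y|^2=|\nabla^\Sigma Y_1|^2+|\nabla^\Sigma Y_2|^2$. Item (a) of the next lemma is due to Manzano~\cite[Theorem 1.2]{Man}. We include a short proof, in which the reduction by a Lorentz transformation is his.

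\begin{lemma}\label{lemma:gradient}
If $\Sigma=\Sigma_u$ is an entire minimal graph, then
\begin{itemize}
\item[(a)] $W\leq C(1+r)$ for some constant $C$;
\item[(b)] $|\nabla^\Sigma Y|^2\leq\min\{1,\,W\Delta v\}$.
\end{itemize}
\end{lemma}

\begin{proof}
The metric of the dual graph is $h=I-p\otimes p$, with $\det h=W^{-2}$, and the metric of $\Sigma$ is $I+Gu\otimes Gu=W^2h$. The Jacobian matrix of $Wp$ is $A=Wh^{-1}D^2v$, which is self-adjoint with respect to $h$. By (L1) and~\eqref{eqn:cmc}, its eigenvalues satisfy $k_1,k_2\geq0$ and $k_1+k_2=1$.

Since $W^2=1+|Wp|^2$ and $hp=W^{-2}p$, we have
\[\df W(p)=\langle p,Ap\rangle=W^2h(p,Ap)\leq W^2h(p,p)=|p|^2=\df v(p).\]
Therefore $W-v$ does not decrease along the solutions of $x'=-p$. Suppose first that $p(0)=0$, so $v\geq v(0)$. Along any such solution $\int_0^\infty|p|^2\df t<\infty$, whence $W\to1$ along a sequence of times. We deduce that $W\leq1+v-v(0)$. In terms of the Lorentzian product, this reads
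\[-\langle\widetilde N,\widetilde N(0)\rangle\leq1-\langle X-X(0),\widetilde N(0)\rangle.\]
This inequality and the class of entire solutions of~\eqref{eqn:cmc} are invariant under the Lorentz transformations that preserve time orientation, so the inequality holds whatever $p(0)$ is. It gives $W\,W(0)(1-|p(0)|)\leq1+2W(0)r$, and (a) follows.

Let $\{e_1,e_2\}$ be an $h$-orthonormal basis with $Ae_j=k_je_j$. Then $|e_j|\leq W$ and $|e_1\times e_2|=W$. Moreover, $\df Y(e_1)=k_2e_1$, $\df Y(e_2)=k_1e_2$ and $D^2v(e_i,e_j)=W^{-1}k_j\delta_{ij}$. Hence
\[|\nabla^\Sigma Y|^2=\frac{k_2^2|e_1|^2+k_1^2|e_2|^2}{W^2},\qquad\Delta v=\frac{k_2|e_1|^2+k_1|e_2|^2}{W^3},\]
and (b) follows because $k_j^2\leq k_j$.
\end{proof}

\subsection{An adapted exhaustion}
For $u=\frac12x_1x_2$, the integral of $W^{-1}|\nabla^\Sigma r|^2$ over $D_R$ is of order $R\log R$. The following substitute for $r$ removes the logarithm, with constants that do not depend on the graph.

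\begin{lemma}\label{lemma:exhaustion}
Let $\Sigma=\Sigma_u$ be an entire minimal graph. The locally Lipschitz function $\varrho=\max\{|Y|,\frac r2\}$ satisfies $|\nabla^\Sigma\varrho|\leq1$ almost everywhere, and
\[\int_{D_R}\frac{|\nabla^\Sigma\varrho|^2}{W}\leq3\pi R\qquad\text{for all }R>0.\]
\end{lemma}

\begin{proof}
At almost every point where $|Y|\geq\frac r2$, Lemma~\ref{lemma:gradient} gives $|\nabla^\Sigma\varrho|^2\leq\min\{1,W\Delta v\}$. Where $|Y|<\frac r2$, we have $|\nabla^\Sigma\varrho|\leq\frac12$ and $W\geq|x-Y|\geq\frac r2$. Thus $W^{-1}|\nabla^\Sigma\varrho|^2\leq\Delta v+\frac1{2r}$ almost everywhere. It remains to note that $\int_{D_R}\Delta v\leq2\pi R$, since $|\nabla v|<1$.
\end{proof}

\section{Half-space theorem and estimates \`a la Collin--Krust}\label{sec:half-space}

The next statement covers properly immersed surfaces with or without boundary, since it only involves the part of the surface above some translate of the graph.

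\begin{theorem}\label{thm:separation}
Let $\Sigma_u\subset\Nil(\tau)$ be an entire minimal graph, and let $S$ be a connected immersed minimal surface on which $w=z-u(x)$ is not constant. Assume that, for some $c<\sup_Sw$, the set $\{w\geq c\}\subset S$ contains no boundary points of $S$ and the immersion is proper on this set. Then $M(r)=\sup_{S\cap C_r}w$, which may be infinite, satisfies
\[\liminf_{r\to\infty}\frac{M(r)}{r}>0.\]
\end{theorem}

The proof consists of an energy estimate for subsolutions and a regularization of the upper envelope of $S$. We fix $\Sigma=\Sigma_u$ and keep the notation of Section~\ref{sec:equation}. Given a Lipschitz function $f$, we define almost everywhere
\[F=T(u+f)-Tu,\qquad q=\langle F,\nabla f\rangle.\]
We call $f$ a \emph{subsolution} in a disk if $\int\langle F,\nabla\phi\rangle\leq0$ for every Lipschitz function $\phi\geq0$ with compact support in that disk. The identity in the following lemma is well known, see~\cite{LR,MN}.

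\begin{lemma}\label{lemma:pointwise}
We have $q=\frac12(W+W_{u+f})|N_{u+f}-N_u|^2$. Moreover, any Lipschitz function $\zeta$ satisfies
\[|\langle F,\nabla\zeta\rangle|\leq\Bigl(\sqrt{2q/W}+q\Bigr)|\nabla^\Sigma\zeta|.\]
\end{lemma}

\begin{proof}
Write $N=N_u$, $N'=N_{u+f}$ and $W'=W_{u+f}$. Since $W'N'-WN=(-\nabla f,0)$, we get $q=\langle N'-N,W'N'-WN\rangle=(W+W')(1-\langle N,N'\rangle)$, which is the identity. In particular, $|N'-N|^2\leq2q/W$. Now split $(\nabla\zeta,0)$ into its tangent and normal parts to $\Sigma$, and use that $\langle N'-N,N\rangle=-\frac12|N'-N|^2$. This gives
\[|\langle F,\nabla\zeta\rangle|=|\langle N'-N,(\nabla\zeta,0)\rangle|\leq|N'-N|\,|\nabla^\Sigma\zeta|+\tfrac12|N'-N|^2|\nabla\zeta|,\]
and we conclude because $|\nabla\zeta|\leq W|\nabla^\Sigma\zeta|$.
\end{proof}

\begin{proposition}\label{prop:energy}
Let $f$ be a Lipschitz subsolution in $D_{7R}$ such that $0\leq f\leq m$, where $m\leq\frac R2$ is a constant. Then, for all $\ell>0$,
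\[\int_{\{\varrho\leq R,\ f<\ell\}}q\leq144\pi\,\frac{\ell\,m}{R}.\]
\end{proposition}

\begin{proof}
For $j\in\{1,2\}$, let $\zeta_j=\min\{1,(j+1-\frac\varrho R)_+\}$. This function equals $1$ on $\{\varrho\leq jR\}$ and vanishes on $\{\varrho\geq(j+1)R\}$, so its support lies in $\overline D_{6R}$. By Lemma~\ref{lemma:exhaustion}, we have $|\nabla^\Sigma\zeta_j|\leq\frac1R$ and $\int W^{-1}|\nabla^\Sigma\zeta_j|^2\leq K$, where $K=\frac{18\pi}R$. Lemma~\ref{lemma:pointwise} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eqn:flux}
\int_B|\langle F,\nabla\zeta_j\rangle|\leq\Bigl(2K\int_Bq\Bigr)^{1/2}+\frac1R\int_Bq
\end{equation}
for every measurable set $B\subset D_{7R}$.

We first take the test function $\phi=(f-m+m\zeta_2)_+$, which vanishes where $\zeta_2$ does. If $B=\{\phi>0\}$, then~\eqref{eqn:flux} gives
\[\int_Bq\leq m\int_B|\langle F,\nabla\zeta_2\rangle|\leq m\Bigl(2K\int_Bq\Bigr)^{1/2}+\frac12\int_Bq,\]
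so $\int_Bq\leq8m^2K$. The set $B$ contains $\{\varrho\leq2R,\ f>0\}$, and $q=0$ almost everywhere on $\{f=0\}$. Hence $\int_{\{\varrho\leq2R\}}q\leq8m^2K$.

Next we take $\phi=\zeta_1\min\{f,\ell\}$ and apply~\eqref{eqn:flux} with $B=\{\varrho\leq2R\}$. We obtain
\[\int_{\{f<\ell\}}\zeta_1q\leq\ell\int|\langle F,\nabla\zeta_1\rangle|\leq\ell\Bigl(4mK+\frac{8m^2K}R\Bigr)\leq8\ell mK,\]
which proves the statement.
\end{proof}

Suppose now that $S$ is as in Theorem~\ref{thm:separation}, with $c=0$ and $M(r)<\infty$ for all $r$. Then the part of $\{w\geq0\}\subset S$ lying over any closed disk is compact. Consequently,
\begin{equation}\label{eqn:envelope}
f(x)=\max\bigl(\{0\}\cup\{w(P):P\in S\text{ lies over }x\}\bigr)
\end{equation}
is well defined, locally bounded and upper semicontinuous. We regularize it by sup-convolution, a standard device in the theory of viscosity solutions~\cite{Jen}, performed here with left translations. The passage to weak subsolutions through Fatou's lemma is as in~\cite{JJ}.

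\begin{lemma}\label{lemma:regularization}
Let $f$ be given by~\eqref{eqn:envelope}. For all $R>0$ and $\delta\in\,]0,1[$, there is a Lipschitz subsolution $\hat f$ in $D_R$ such that
\[f(x)\leq\hat f(x)\leq\delta+\max_{|y-x|\leq\delta}f(y)\qquad\text{for all }x\in D_R.\]
\end{lemma}

\begin{proof}
Put $U=u+f$ and, for $\varepsilon>0$, define
\[U_\varepsilon(x)=\max_{|y|\leq R+1}\Bigl(U(y)+\tfrac12\,x\times y-\tfrac1{2\varepsilon}|x-y|^2\Bigr),\qquad\hat f=U_\varepsilon-u.\]
The function $U_\varepsilon+\frac1{2\varepsilon}r^2$ is convex on $\R^2$, so $\hat f$ is Lipschitz in $D_R$. Let $x\in D_R$. Comparing with $y=x$, we see that $U_\varepsilon(x)\geq U(x)$ and that any maximizer $y$ satisfies $|x-y|\leq C\sqrt\varepsilon$, with $C$ independent of $x$ and $\varepsilon$. Since $x\times y=(x-y)\times y$ and $u$ is continuous, we can fix $\varepsilon$ so small that $|x-y|\leq\delta$ and the inequalities in the statement hold.

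By Alexandrov's theorem, $U_\varepsilon$ has a second order Taylor polynomial $Q$ at almost every $x_0\in D_R$. Let $y_0$ be a maximizer for such a point, and set $a=x_0-y_0$ and $b=-\frac1{2\varepsilon}|a|^2$. For $y$ close to $y_0$,
\[U_\varepsilon(y+a)\geq U(y)+\tfrac12\,a\times y+b,\]
with equality at $y_0$. There is a small minimal disk in $\{z\leq U\}$ having $(y_0,U(y_0))$ as an interior point: we take it in $S$ if $f(y_0)>0$, and in $\Sigma$ otherwise. For every $\eta>0$, its image under $L_{a,b}$ touches the graph of $Q+\eta|x-x_0|^2$ from below at the point over $x_0$. This image is therefore a graph near $x_0$. Comparing Hessians in~\eqref{eqn:minimal} and letting $\eta\to0$, we find that $\div TQ\geq0$ at $x_0$.

Let $U^n$ be standard mollifications of $U_\varepsilon$. Their first and second derivatives converge almost everywhere to the pointwise derivatives of $U_\varepsilon$, so $\lim_n\div TU^n\geq0$ almost everywhere in $D_R$. Furthermore, $D^2U^n\geq-\frac1\varepsilon I$, so $\div TU^n\geq-\frac2\varepsilon$ by the expression in~\eqref{eqn:minimal}. If $\phi\geq0$ is Lipschitz with compact support in $D_R$, Fatou's lemma gives
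\[-\int\langle TU_\varepsilon,\nabla\phi\rangle=\lim_{n\to\infty}\int\phi\,\div TU^n\geq0.\]
As $\div Tu=0$, this means that $\hat f$ is a subsolution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Adding a constant to $u$, we may assume that $c=0$. The function $M$ is non-decreasing and eventually positive. If the conclusion fails, then $M(r)<\infty$ for all $r$, and there are radii $R_k\to\infty$ such that $m_k=M(8R_k)+1$ satisfies $m_k/R_k\to0$.

Let $f$ be given by~\eqref{eqn:envelope}, and let $f_k$ be the subsolution in $D_{7R_k}$ provided by Lemma~\ref{lemma:regularization} with $\delta=\frac1k$. For large $k$ we have $0\leq f_k\leq m_k\leq\frac12R_k$. Also $f_k\to f$ pointwise, because $f$ is upper semicontinuous. Fix a disk $D_\rho$ and put $\ell=1+\sup_{D_{\rho+1}}f$. For large $k$, both $f_k<\ell$ and $\varrho\leq R_k$ hold in $D_\rho$. By Proposition~\ref{prop:energy}, the densities $q_k$ of $f_k$ satisfy
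\[\int_{D_\rho}q_k\leq144\pi\,\frac{\ell\,m_k}{R_k}\longrightarrow0.\]
The field $Gu$ is bounded in $D_\rho$, and $\sqrt{1+|\cdot|^2}$ is strictly convex. Hence, for each $\eta>0$, there is $C_\eta$ such that $|\nabla f_k|\leq\eta+C_\eta q_k$ in $D_\rho$ for all $k$. Thus $\nabla f_k\to0$ in $L^1(D_\rho)$. Since $\rho$ is arbitrary, $f$ is almost everywhere equal to a constant $c_0\geq0$.

The open set $\{w>c_0\}\subset S$ projects into the null set $\{f>c_0\}$, so it is everywhere tangent to $\partial_z$. If it contained a point $P$, the forward integral curve of $\partial_z$ from $P$ would remain in the compact set of points of $S$ on the same fiber with $w\geq w(P)$. This is impossible, since $w$ increases at unit speed along that curve. Therefore $w\leq c_0$ on $S$, and in particular $c_0>0$. As $f$ takes the value $c_0$, the function $w$ attains its maximum at an interior point of $S$. The maximum principle, applied to $S$ and $\Sigma_{u+c_0}$, shows that $w$ is constant, which is a contradiction.
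\end{proof}

The isometry $(x_1,x_2,z)\mapsto(x_1,-x_2,-z)$ shows that Theorem~\ref{thm:separation} also holds with $-w$ in place of $w$. We obtain two consequences.

\begin{corollary}\label{coro:half-space}
Let $\Sigma_u\subset\Nil(\tau)$ be an entire minimal graph, and let $m\geq0$ be a non-decreasing function with $\liminf_{r\to\infty}\frac{m(r)}r=0$. Any connected properly immersed minimal surface without boundary contained in $\{z\leq u(x)+m(r)\}$, or in $\{z\geq u(x)-m(r)\}$, is a vertical translate of $\Sigma_u$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:separation}, $z-u(x)$ is constant on the surface. Its image is then open and closed in a vertical translate of $\Sigma_u$.
\end{proof}

\begin{corollary}\label{coro:collin-krust}
Let $\Sigma_u\subset\Nil(\tau)$ be an entire minimal graph, and let $\Omega\subset\R^2$ be a domain, possibly the whole plane. Suppose that $\tilde u\in C^\infty(\Omega)\cap C^0(\overline\Omega)$ has minimal graph, that $\tilde u=u$ on $\partial\Omega$, and that $\tilde u-u$ is not constant. Then
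\[\liminf_{r\to\infty}\ \frac1r\sup_{\Omega\cap D_r}|\tilde u-u|>0.\]
\end{corollary}

\begin{proof}
By symmetry, we can assume that $\sup(\tilde u-u)>c>0$ for some $c$. The set $\{\tilde u-u\geq c\}\subset\Omega$ is closed in $\R^2$, so Theorem~\ref{thm:separation} applies to the graph of $\tilde u$ over $\Omega$.
\end{proof}

\begin{remark}
The linear rate is optimal for every entire minimal graph. Indeed, $L_{a,0}(\Sigma_u)$ is the graph of $u_a(x)=u(x-a)+\frac12a\times x$, and $u_a-u=O(r)$ by Lemma~\ref{lemma:gradient}. By~\eqref{eqn:twin}, the derivative of $u_{ta}$ at $t=0$ is $a\times Y$. Since $\div Y=1$, the difference $u_a-u$ cannot be constant for all $a$.
\end{remark}

\section{Asymptotic cones and cylindrical area growth}\label{sec:cones}

Let $E\subset\Sph^1$ be a closed set with at least two points. The components of $\Sph^1\smallsetminus E$ will be called gaps. We write them as intervals of angles $]\theta_j-\gamma_j,\theta_j+\gamma_j[$, with $0<\gamma_j<\pi$. For any $\tau>0$, we define
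\begin{equation}\label{eqn:cone}
U_E(re^{i\theta})=\begin{cases}
0&\text{if }e^{i\theta}\in E,\\[2pt]
\tau r^2\,\dfrac{\sin(s)\sin(\gamma_j-|s|)}{\sin(\gamma_j)}&\text{if }\theta=\theta_j+s\text{ with }|s|<\gamma_j.
\end{cases}
\end{equation}
This function is continuous, because at most one $\gamma_j$ exceeds $\frac\pi2$, and hence $|U_E|\leq Cr^2\operatorname{dist}(e^{i\theta},E)$. Its graph is invariant under the Heisenberg dilations $(x,z)\mapsto(\lambda x,\lambda^2z)$. For example, $U_{\Sph^1}=0$, and $U_E=\tau x_1x_2$ for $E=\{(0,\pm1)\}$.

\begin{theorem}\label{thm:cone}
Let $\Sigma_u\subset\Nil(\tau)$ be an entire minimal graph. There is a unique closed set $E\subset\Sph^1$ with at least two points such that $u=U_E+o(r^2)$ as $r\to\infty$, uniformly in the direction. Moreover,
\begin{equation}\label{eqn:area}
\lim_{R\to\infty}\frac{\area(\Sigma_u\cap C_R)}{R^3}=\frac{2\pi\tau}3+\frac{4\tau}3\sum_j\Bigl(\tan\frac{\gamma_j}2-\frac{\gamma_j}2\Bigr).
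\end{equation}
Conversely, every closed set with at least two points arises from some entire minimal graph.
\end{theorem}

\begin{proof}
For $\lambda\geq1$, consider the rescaled functions
\[u_\lambda(x)=\lambda^{-2}u(\lambda x),\qquad v_\lambda(x)=\lambda^{-1}v(\lambda x),\qquad\omega_\lambda(x)=\lambda^{-1}W(\lambda x).\]
Equation~\eqref{eqn:twin} becomes $\omega_\lambda\nabla v_\lambda=J\nabla u_\lambda+\frac x2$. By convexity, $v_\lambda$ converges as $\lambda\to\infty$ to a convex, $1$-Lipschitz and positively homogeneous function $V$, and $\nabla v_\lambda\to\nabla V$ wherever $V$ is differentiable. By Lemma~\ref{lemma:gradient}, $\omega_\lambda$ and $\nabla u_\lambda$ are locally uniformly bounded. Hence any sequence $\lambda\to\infty$ has a subsequence along which $u_\lambda$ converges locally uniformly to a locally Lipschitz function $U$ with $U(0)=0$, and $\omega_\lambda$ converges weakly$^*$ in $L^\infty_{\rm loc}$ to some $\omega\geq0$. In the limit,
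\begin{equation}\label{eqn:limit}
\omega\nabla V=J\nabla U+\frac x2,\qquad\div(\omega\nabla V)=1,
\end{equation}
the second equation being understood in the sense of distributions. We will show that~\eqref{eqn:limit} determines $U$ and $\omega$ in terms of $V$.

We begin by recovering the description of $V$ in~\cite{Tre,CT}. If $|\nabla V(x)|<1$, then $W(\lambda x)$ stays bounded, so $\omega=0$ almost everywhere on $\{|\nabla V|<1\}$. The gradient of a convex function is continuous on its domain of definition. Thus, if $|\nabla V|<1$ at some point, then $\omega$ would vanish on an open set, contradicting~\eqref{eqn:limit}. It follows that the closure $E$ of the image of $\nabla V$ lies in $\Sph^1$, and $V(x)=\max_{\xi\in E}\langle x,\xi\rangle$. The set $E$ is not a single point $\xi$, since $\partial_\xi\omega=1$ has no non-negative solution in $\R^2$.

Consider now the open sector over a gap of half-angle $\gamma$. Its bisector divides it into two halves. On each of them $\nabla V$ is constant, equal to the adjacent endpoint $\xi$ of the gap. Rotate the coordinates so that $\xi=(1,0)$, and put $d=x_1-|x_2|\cot\gamma$. The half under consideration is $\{x_2>0,\ d>0\}$ or $\{x_2<0,\ d>0\}$, so it is a union of half-lines that leave the bisector in the direction $\xi$. There $\partial_{x_1}\omega=1$, whence $\omega=d+\beta(|x_2|)$ for some locally bounded function $\beta$. Since $\omega\geq0$, we have $\beta\geq0$.

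Let $\beta_+$ and $\beta_-$ be the functions obtained in the two halves, and let $b(t)$ be the point of the bisector at distance $t/\sin\gamma$ from the origin. If $\phi$ is smooth with compact support in the sector, integration by parts along the half-lines gives
\[-\int\omega\langle\nabla V,\nabla\phi\rangle=\int\phi+\int_0^\infty\bigl(\beta_+(t)+\beta_-(t)\bigr)\phi(b(t))\df t.\]
By~\eqref{eqn:limit}, the last integral vanishes for all $\phi$. Hence $\beta_+=\beta_-=0$, that is, $\omega=d$ in each half. The first equation in~\eqref{eqn:limit} now reads $\nabla U=(-\frac{x_2}2,\frac{x_1}2-d)$. As $U(0)=0$, we get $U=-\frac12x_2d$. In terms of the angle $s$ measured from the bisector,
\[d=r\,\frac{|\sin s|}{\sin\gamma},\qquad x_2=-\operatorname{sign}(s)\,r\sin(\gamma-|s|).\]
Therefore $U=U_E$ on the sector.

On the cone over $E$ we have $V=r$, whereas $V\leq r$ everywhere. Thus $\nabla V=\frac xr$ almost everywhere on this cone, and~\eqref{eqn:limit} implies that $\partial_rU=0$ almost everywhere on it. By Fubini's theorem, $U$ vanishes on almost every ray of the cone. We have proved that $U=U_E$ almost everywhere in $\R^2$, hence everywhere by continuity. Also $\nabla U=0$ almost everywhere on the cone over $E$, so $\omega=\frac r2$ there.

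The limits $U$ and $\omega$ do not depend on the subsequence. Consequently $u=U_E+o(r^2)$, and
\[\frac{\area(\Sigma_u\cap C_R)}{R^3}=\int_{D_1}\omega_R\longrightarrow\int_{D_1}\omega=\frac{|E|}6+\frac23\sum_j\tan\frac{\gamma_j}2.\]
Since $|E|=2\pi-2\sum_j\gamma_j$, this is~\eqref{eqn:area} for $\tau=\frac12$. Every set $E$ occurs by (L2). Finally, $U_E$ determines $E$: as $\omega>0$ almost everywhere, $\nabla V$ is the direction of $J\nabla U_E+\frac x2$.
\end{proof}

In particular, the limit in~\eqref{eqn:area} takes its least value $\frac{2\pi\tau}3$ if and only if $u=o(r^2)$. At the other extreme, the smallest sets $E$ give a Bernstein-type theorem for the entire minimal graphs invariant under a $1$-parameter group of left translations, which were found explicitly in~\cite{FMP}.

\begin{corollary}\label{coro:bernstein}
An entire minimal graph $\Sigma_u\subset\Nil(\tau)$ is invariant under a $1$-parameter group of left translations if and only if $E$ has exactly two points. In particular, if $u=\tau x_1x_2+o(r^2)$, then $u=\tau x_1x_2+bx_1+c$ for some $b,c\in\R$.
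\end{corollary}

\begin{proof}
The translate $L_{ta,0}(\Sigma_u)$ is a graph whose field $G$ at $x$ equals $Gu(x-ta)$. Hence the invariance is equivalent to $\partial_aGu=0$ for some $a\neq0$. This amounts to $\partial_a\nabla v=0$, that is, to the image of $\nabla v$ lying in a line. That image is contained in the convex hull of $E$, by convexity of $v$, and its closure contains $E$. The first assertion follows. If $E=\{(0,\pm1)\}$, then $v$ only depends on $x_2$, so $Wp=(0,x_2+b)$ by~\eqref{eqn:cmc}, and it suffices to integrate~\eqref{eqn:twin}.
\end{proof}

\section{Entire graphs with linear height growth}\label{sec:linear}

We say that $u$ has linear growth if $|u|\leq C(1+r)$ for some constant $C$. Functions on $\Sph^1$ will be written as functions of the angle $\theta$.

\begin{theorem}\label{thm:linear}
If $\Sigma_u\subset\Nil(\tau)$ is an entire minimal graph with linear growth, then the limit
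\[\psi(\theta)=\lim_{r\to\infty}\frac{u(re^{i\theta})}r\]
exists for almost every $\theta$. Moreover:
\begin{itemize}
\item[(a)] The map $u\mapsto\psi$ is a bijection from the entire minimal graphs with linear growth, up to vertical translations, onto $\{\psi\in L^\infty(\Sph^1):\int_0^{2\pi}\psi=0\}$.
\item[(b)] If $\psi$ has a continuous representative, then $\frac1ru(re^{i\theta})$ converges uniformly to it.
\end{itemize}
\end{theorem}

We will see that $\psi$ is a multiple of the derivative of the null support function~\eqref{eqn:support}. If $\varphi_v$ is finite and continuous, then the limit in~\eqref{eqn:support} is uniform by Dini's theorem. The maximum principle for~\eqref{eqn:cmc} on large disks then shows that any two entire solutions with finite continuous support functions satisfy
\begin{equation}\label{eqn:comparison}
\sup_{\R^2}|v_1-v_2|\leq\max_{\Sph^1}|\varphi_{v_1}-\varphi_{v_2}|.
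\end{equation}
We also note that~\eqref{eqn:twin} gives, in polar coordinates,
\begin{equation}\label{eqn:radial}
\partial_ru=\frac Wr\,\partial_\theta v.
\end{equation}

\begin{lemma}\label{lemma:fatou}
Suppose that $\varphi=\varphi_v$ is finite and continuous. If $\varphi$ is differentiable at $\theta$, then
\[\lim_{r\to\infty}\partial_ru(re^{i\theta})=-\tfrac12\varphi'(\theta).\]
If $\varphi\in C^1(\Sph^1)$, then the convergence is uniform in $\theta$.
\end{lemma}

\begin{proof}
After a rotation, we can assume that the given angle is $0$. Put $b=-\varphi'(0)$ and consider the translated solution $\hat v(x_1,x_2)=v(x_1,x_2-b)+\varphi(0)$. Its support function
\[\hat\varphi(\theta)=\varphi(\theta)-\varphi(0)-\varphi'(0)\sin\theta\]
is $o(\theta)$ as $\theta\to0$. By~\eqref{eqn:radial}, $\partial_ru(r,0)$ is the $x_2$-component of the future unit normal to the graph of $\hat v$ at the point $P_r=(r,b,\hat v(r,b))$.

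Take the null coordinates $s=z+x_1$ and $t=z-x_1$ in $\LL^3$, and let $\sigma=\tan\frac\theta2$. By~\eqref{eqn:support},
\[g(\sigma):=(1+\sigma^2)\hat\varphi(\theta)=\sup\,(2\sigma x_2-t-\sigma^2s),\]
where the supremum is taken over the graph of $\hat v$. For $\lambda>0$, the boost $(s,t,x_2)\mapsto(s/\lambda,\lambda t,x_2)$ maps this graph onto the graph of another entire solution $v^\lambda$ of~\eqref{eqn:cmc}. The above formula shows that its support function is
\[\varphi^\lambda(\theta)=\frac{\lambda\,g(\sigma/\lambda)}{1+\sigma^2}\quad\text{for }|\theta|<\pi,\qquad\varphi^\lambda(\pi)=\frac{\hat\varphi(\pi)}\lambda,\]
which is continuous. Since $\hat\varphi$ is bounded and $\hat\varphi=o(\theta)$, for each $\eta>0$ there is $C_\eta$ such that $|g(\sigma)|\leq\eta|\sigma|+C_\eta\sigma^2$ for all $\sigma\in\R$. Hence $|\varphi^\lambda|\leq\eta+C_\eta/\lambda$. By~\eqref{eqn:comparison}, $v^\lambda$ converges uniformly on $\R^2$ to the hyperboloid $v_*$ as $\lambda\to\infty$. All these functions are convex, so $\nabla v^\lambda\to\nabla v_*$ locally uniformly.

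We now choose $\lambda=s(P_r)=2r+o(1)$. The boost sends $P_r$ to a point $(y,b,v^\lambda(y,b))$ such that $y+v^\lambda(y,b)=1$. Therefore $y+v_*(y,b)\to1$ as $r\to\infty$. The map $y\mapsto y+v_*(y,b)$ is a homeomorphism from $\R$ onto $]0,\infty[$, so $y$ stays bounded. The boost does not change the $x_2$-component of the normal, and for $v_*$ this component equals $\frac b2$ along the line $x_2=b$. We conclude that $\partial_ru(r,0)\to\frac b2$.

If $\varphi$ is of class $C^1$, then $b$ is bounded and $C_\eta$ can be chosen independently of the initial angle, so all the above limits are uniform in that angle.
\end{proof}

\begin{lemma}\label{lemma:lipschitz}
An entire minimal graph has linear growth if and only if the support function $\varphi$ of its dual graph is finite and Lipschitz.
\end{lemma}

\begin{proof}
Suppose that $\varphi$ has Lipschitz constant $\Lambda$. Applying~\eqref{eqn:comparison} to $v$ and its rotations about the origin, we get $|\partial_\theta v|\leq\Lambda$. By~\eqref{eqn:radial} and Lemma~\ref{lemma:gradient}, $\partial_ru$ is bounded for $r\geq1$, so $u$ has linear growth.

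Conversely, suppose that $u$ has linear growth. We compare it with the zero section by taking $F=Tu-T0$ and $q=\langle F,\nabla u\rangle$. The letter $C$ will denote constants independent of $R\geq1$. Since $W_0\geq\frac r2$, Lemma~\ref{lemma:pointwise} gives $q\geq\frac r4|F|^2$. Let $\zeta=\min\{1,(3-\frac rR)_+\}$. Testing $\div F=0$ with $u\zeta^2$, we obtain
\[\int\zeta^2q\leq2\int|u|\,\zeta\,|F|\,|\nabla\zeta|\leq C\int_{D_{3R}\smallsetminus D_{2R}}\zeta|F|\leq C\Bigl(R\int\zeta^2q\Bigr)^{1/2}.\]
Thus $\int_{D_{2R}}q\leq CR$. As $v_*$ is radial, $|F|=|\nabla v-\nabla v_*|\geq\frac1r|\partial_\theta v|$. It follows that
\[\int_R^{2R}\!\!\int_0^{2\pi}|\partial_\theta v|^2\df\theta\df r\leq CR.\]
Hence there are radii $r_k\to\infty$ such that the derivatives of $\varphi_k(\theta)=r_k-v(r_ke^{i\theta})$ are bounded in $L^2(\Sph^1)$. The functions $\varphi_k$ converge pointwise to $\varphi$, which is finite at some point by (L3). They are therefore bounded in $H^1(\Sph^1)$, so $\varphi$ is finite and absolutely continuous. By Lemma~\ref{lemma:fatou}, $|\varphi'(\theta)|=2\lim_{r\to\infty}\frac1r|u(re^{i\theta})|\leq C$ for almost every $\theta$, and $\varphi$ is Lipschitz.
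\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
By the duality, (L3) and Lemma~\ref{lemma:lipschitz}, the map $u\mapsto\varphi$ is a bijection from the entire minimal graphs with linear growth onto the Lipschitz functions on $\Sph^1$, both taken up to additive constants. Lemma~\ref{lemma:fatou} shows that $\psi$ exists and equals $-\frac12\varphi'$ almost everywhere. Differentiation identifies Lipschitz functions modulo constants with bounded measurable functions of zero mean, so we get (a). If $\psi$ has a continuous representative, then $\varphi$ is of class $C^1$, and (b) follows from the last assertion of Lemma~\ref{lemma:fatou}.
\end{proof}

\begin{remark}
The second and third rows of Table~\ref{table} describe different classes. By (L3), we can prescribe a continuous support function that is not Lipschitz. Then $v-r$ is bounded, so $E=\Sph^1$ and $u=o(r^2)$, but $u$ does not have linear growth by Lemma~\ref{lemma:lipschitz}.
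\end{remark}

We finish by combining Theorems~\ref{thm:separation} and~\ref{thm:linear}. Given $\psi\in C^0(\Sph^1)$ with zero mean, let $u_\psi$ be the corresponding entire solution, so that $u_\psi=r\psi(\theta)+o(r)$.

\begin{corollary}\label{coro:cones}
Let $\psi\in C^0(\Sph^1)$, and let $S\subset\Nil(\tau)$ be a connected properly immersed minimal surface without boundary contained in a region $z\leq r\psi(\theta)+o(r)$. Then $\int_0^{2\pi}\psi\geq0$, and equality forces $S$ to be a vertical translate of the graph of $u_\psi$. Conversely, if $\int_0^{2\pi}\psi>0$, then the region $z\leq r\psi(\theta)$ contains an infinite-dimensional family of entire minimal graphs.
\end{corollary}

\begin{proof}
Suppose that the mean $\bar\psi$ of $\psi$ is non-positive, and put $\psi_0=\psi-\bar\psi\geq\psi$. Then $S$ lies in a region $z\leq u_{\psi_0}+o(r)$. By Corollary~\ref{coro:half-space}, $S$ is a vertical translate of the graph of $u_{\psi_0}$. This implies that $\psi_0\leq\psi$, so $\bar\psi=0$. If $\bar\psi>0$, take any continuous $\psi_1<\psi$ with zero mean. Then $u_{\psi_1}-c\leq r\psi(\theta)$ on $\R^2$ for $c$ large enough.
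\end{proof}

\end{document}
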